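# Uniqueness, oscillation and instability of Stokes waves up to the highest wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Nekrasov's equation for deep-water Stokes waves has exactly one positive solution for every admissible value of its parameter. The waves therefore form a single analytic curve from flat water to the highest wave. Along this curve we prove the Longuet-Higgins–Fox law: speed and energy oscillate infinitely often, with interlacing extrema. We also prove that every energy extremum is an instability bifurcation, that all sufficiently steep waves are spectrally unstable to co-periodic perturbations, and that the number of unstable eigenvalues tends to infinity. The proofs use no numerical computation and no nondegeneracy hypothesis.

## 1. Introduction

### 1.1 Setting

The depth is infinite, gravity is 1, and the wavelength is $2\pi$. Write $\langle f\rangle$ for the mean of a $2\pi$-periodic function and $\langle f,g\rangle=\langle fg\rangle$. The operators $\mathcal H$ and $K=-\mathcal H\partial_s$ have symbols $i\operatorname{sgn}k$ and $|k|$.

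A function is called *holomorphic* if it has a bounded holomorphic extension to the lower half-plane. An example is $u+i\mathcal Hu$ for smooth real $u$. The mean of a periodic holomorphic function is its value at $-i\infty$.

A **Stokes wave** with parameter $\nu>0$ is a continuous, odd, $2\pi$-periodic function $\theta\not\equiv0$, with $0\le\theta\le\pi/2$ on $[0,\pi]$, that solves Nekrasov's equation
$$
\theta=K^{-1}(m\sin\theta),\qquad m=\frac1{3Q},\qquad Q(s)=\nu+\int_0^s\sin\theta .\tag{1}
$$
These are the smooth symmetric waves whose profile falls monotonically from crest to trough [T]. Here $s$ is the conformal coordinate and $\theta$ is the inclination of the surface. The parameter is $\nu=q^3/(3c)$, where $c$ is the wave speed and $q$ is the relative fluid speed at the crest. The highest wave corresponds to $\nu\to0$.

The elevation $\eta(s)$ solves Babenko's equation
$$
(c^2K-1)\eta=\tfrac12K\eta^2+\eta K\eta .\tag{2}
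$$
The momentum and energy are
$$
P=c\langle K\eta,\eta\rangle,\qquad H=\tfrac12c^2\langle K\eta,\eta\rangle+\tfrac12\langle\eta^2,1+K\eta\rangle .
$$
The co-periodic stability problem, in the form used by Dyachenko and Pelinovsky [DP], is
$$
Kw=\lambda\mathcal Mv,\qquad \mathcal Lv=\lambda(\mathcal M^*w-2c\mathcal Hv),\tag{3}
$$
where
$$
\mathcal M=1+K\eta+\eta'\mathcal H,\qquad \mathcal L=c^2K-(1+K\eta)-\eta K-K(\eta\,\cdot).
$$

### 1.2 Previous results

*Existence and uniqueness.* Stokes waves exist for all $0<\nu<1/3$ [KN], and subsequences converge as $\nu\to0$ to a wave with a $120^\circ$ corner [AFT]. Kobayashi [K] gave computer-assisted uniqueness proofs for a bounded range of $1/\nu$ and for the highest wave. To my knowledge, uniqueness for all $\nu$ has remained open.

*Oscillation.* Longuet-Higgins and Fox [LF] predicted infinitely many oscillations of $c$ and $H$ by formal matched asymptotics. Following Plotnikov [P], Buffoni, Dancer and Toland [BDT] proved that the Morse index is unbounded along the branch; [Sh] gives a quantitative version. This yields infinitely many points that are either turning points or secondary bifurcations, without deciding which. Recent work still describes the oscillations as supported by asymptotic and numerical evidence [BDSD].

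*Instability.* Tanaka [Ta] and Saffman [Sa] found, numerically and formally, that stability changes at energy extrema. Assuming $\ker\mathcal L=\operatorname{span}\eta'$, [DP] proves that the zero eigenvalue of (3) gains multiplicity exactly at critical points of $H$, and derives a normal form; see also [DMP]. An infinite sequence of such bifurcations is conjectured in [DDS, DP]. For solitary waves, Lin [L] obtained infinitely many intervals of unstable waves, assuming that no secondary bifurcation occurs, and announced an extension to periodic waves.

### 1.3 New results

A dot denotes $\partial_\nu$.

**Theorem 1 (uniqueness).** *There is exactly one Stokes wave for each $\nu\in(0,1/3)$, and none for $\nu\ge1/3$. It depends analytically on $\nu$. This curve has no secondary bifurcation among even $2\pi$-periodic solutions of (2).*

Let $\kappa\approx0.714$ be the positive root of $\kappa\tanh(\pi\kappa/2)=1/\sqrt3$.

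**Theorem 2 (the Longuet-Higgins–Fox law).** *There are real constants with $A_1A_2\sin(\alpha_1-\alpha_2)\ne0$ such that*
$$
c=c_*+\nu\,[A_1\cos(\kappa\log\nu+\alpha_1)+r_1],\qquad
H=H_*+\nu\,[A_2\cos(\kappa\log\nu+\alpha_2)+r_2],
$$
*where $(\nu\partial_\nu)^kr_i\to0$ as $\nu\to0$ for every $k\ge0$. The wave height is $h_*-\frac12(3c_*\nu)^{2/3}+O(\nu)$ and is strictly monotone for small $\nu$.*

Thus $c$ and $H$ each have infinitely many extrema. For small $\nu$ their critical points are nondegenerate and interlace. The ratio of consecutive critical points of either function tends to $e^{-\pi/\kappa}$.

Let $N(\nu)$ be the number of eigenvalues $\lambda>0$ of (3), counted with geometric multiplicity. Define a signed count $j(\nu)$ of energy extrema as follows. Put $j=0$ near $\nu=1/3$. As $\nu$ decreases through a zero of $\dot H$, add 1 if $\dot c\dot H$ changes from positive to negative, and subtract 1 for the opposite change.

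**Theorem 3 (instability).**

(a) *$\dot c$ and $\dot H$ never vanish together, and $N(\nu)\ge|j(\nu)|$ whenever $\dot H(\nu)\ne0$. In particular, the waves just past the first energy maximum are unstable.*

(b) *At every local extremum $\nu_0$ of $H$, a positive eigenvalue tends to zero as $\nu\to\nu_0$ from at least one side.*

(c) *For small $\nu$, $j$ increases by one at each energy extremum as the height increases. There is a constant $C$ such that*
$$
N(\nu)\ge\frac\kappa\pi\log\frac1\nu-C\qquad(0<\nu<\tfrac13).
$$

We do not prove a matching upper bound on $N$, the sign of the normal-form coefficient of [DP] at each extremum, or nonlinear instability.

The main new step is Proposition 4. Its combination of a quadratic identity with a monotone coefficient is in the spirit of [FLS]. Section 3 uses Plotnikov's transformation [P]. Section 4 adapts the index-difference idea of Jones [J] and Grillakis [G]. Section 5 follows the inner and outer decomposition of [LF].

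## 2. Uniqueness

On odd functions, $K^{-1}$ has the kernel
$$
\frac1\pi\log\left|\frac{\sin\frac12(s+s')}{\sin\frac12(s-s')}\right|\ \ge\ \frac{\log2}{2\pi}\sin s\sin s',\qquad 0<s,s'<\pi.\tag{4}
$$
A Stokes wave is smooth by bootstrapping. By (4), it is bounded below on $[0,\pi]$ by a positive multiple of $\sin s$. Equation (1) says that $\omega=\frac13\log Q+i\theta$ is holomorphic. We have
$$
\omega'=m\sin\theta+i\theta',\qquad m'=-3m^2\sin\theta .
$$

The physical wave is recovered from
$$
W=e^{\langle\omega\rangle-\omega},\qquad c^2=3e^{3\langle\omega\rangle},\qquad c^2-2\eta=c^2|W|^{-2}=(3cQ)^{2/3}.\tag{5}
$$
Indeed, $|W|^3=c^2m$ gives $\eta'=\operatorname{Im}W$, so $W=1+K\eta+i\eta'$. Equation (2) then expresses that $(c^2-2\eta)\overline W=c^2/W$ is holomorphic with mean $c^2$.

Put
$$
V=m\cos\theta-\theta' .
$$

**Lemma 1.** *We have $V>0$. On $[0,\pi]$, $\cos\theta>0$, the function $m/\cos\theta$ is nonincreasing, and $Q\sin\theta\le s$.*

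*Proof.* The first claim is the classical sign of the pressure gradient. Let $z'=W$ in the half-plane $\zeta=s+iy$, $y\le0$, with $\operatorname{Im}z=\eta$ on $y=0$. The periodic function
$$
p=\tfrac12c^2(1-|W|^{-2})-\operatorname{Im}z
$$
is superharmonic, vanishes on $y=0$, and tends to $+\infty$ as $y\to-\infty$. Hopf's lemma gives $0<-p_y=c^2|W|^{-2}V$ on $y=0$.

Thus $Q\theta'<\frac13\cos\theta$. On $[0,\pi]$ it follows that
$$
(Q\cos\theta)'=\sin\theta\,(\cos\theta-Q\theta')\ge0,\qquad (Q\sin\theta)'\le\sin^2\theta+\tfrac13\cos^2\theta\le1.
$$
These give the other claims. ∎

**Lemma 2.** *Let $B>0$ be even and continuous. Suppose $Kf_0=Bf_0$, where $f_0$ is odd and positive on $(0,\pi)$. Then $\langle(K-B)f,f\rangle\ge0$ for all odd $f\in H^{1/2}$, with equality only for multiples of $f_0$.*

*Proof.* The compact self-adjoint operator $B^{1/2}K^{-1}B^{1/2}$ on $L^2(0,\pi)$ has a positive kernel. It has the positive eigenfunction $B^{1/2}f_0$ with eigenvalue 1. By the Perron–Frobenius theorem, this eigenvalue is simple and is the largest. ∎

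By (1), Lemma 2 applies to $B=m\sin\theta/\theta$.

**Lemma 3.** *We have*
$$
\int_0^\pi m\cos\theta\,(2-\cos\theta)(1-\cos s)\,ds\le\pi .\tag{6}
$$
*Consequently $I:=\int_0^\pi m\cos\theta\,(1-\cos s)\,ds<\pi$.*

*Proof.* We use the inequality $\sin x/x\ge\frac12(1+\cos x)$ on $[0,\pi]$ twice. First, Lemma 2 with $f=\sin s$ gives
$$
\int_0^\pi m(1+\cos\theta)\sin^2s\le\pi .
$$
Next, $(\sin s\,(1-\cos s))'=2\sin^2s-(1-\cos s)$. Integrate by parts and use $3m\ge\sin\theta/s$ from Lemma 1:
$$
\int_0^\pi m\,[2\sin^2s-(1-\cos s)]=\int_0^\pi3m^2\sin\theta\sin s\,(1-\cos s)\ge\frac12\int_0^\pi m\sin^2\theta\sin^2s .
$$
Combining the two inequalities gives
$$
\int_0^\pi m(1-\cos s)\le\pi+\frac12\int_0^\pi m(1-\cos\theta)^2\sin^2s .
$$
Since $\frac12\sin^2s\le1-\cos s$, this implies (6). Finally, $I<\pi$ because $\theta\not\equiv0$. ∎

**Proposition 4 (nondegeneracy).** *Let $\phi$ be smooth, periodic and odd. Put $F=\int_0^s\phi\cos\theta$ and $u=mF$. If $\phi=\mathcal Hu$, then $\phi=0$.*

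*Proof.* Write $(u+i\phi)^2=\sum_{k\ge0}b_ke^{-iks}$. The $b_k$ are real, $b_0=\langle u\rangle^2$, and $\sum b_k=u(0)^2=0$. Since $\int_0^\pi\sin ks\cot(s/2)\,ds=\pi$ for $k\ge1$,
$$
\int_0^\pi2u\phi\cot\frac s2\,ds=\pi\langle u\rangle^2 .\tag{7}
$$
Now $2u\phi=(m/\cos\theta)(F^2)'$. Integrate by parts in (7). The boundary terms vanish and $m/\cos\theta$ is nonincreasing, so
$$
J:=\int_0^\pi\frac{mF^2}{\cos\theta\,(1-\cos s)}\,ds\le\pi\langle u\rangle^2 .
$$
By Cauchy–Schwarz,
$$
\pi^2\langle u\rangle^2=\Big(\int_0^\pi mF\Big)^2\le IJ .
$$
Hence $\pi J\le IJ$. Lemma 3 forces $J=0$, so $F=0$ and $\phi=0$. ∎

**Proof of Theorem 1.** Let $\Sigma$ be the set of all Stokes waves $(\nu,\theta)$. Testing (1) against $\sin s$ gives
$$
\int_0^\pi\theta\sin s=\int_0^\pi m\sin\theta\sin s .\tag{8}
$$
Since $m\sin\theta<\theta/(3\nu)$ on $(0,\pi)$, we get $\nu<1/3$.

The linearization of (1) at fixed $\nu$ is $\phi\mapsto\phi-\mathcal H(mF)$. On odd $C^k$ functions, $k\ge1$, it is the identity plus a compact operator. It is therefore invertible by Proposition 4. The conditions $0<\theta<\pi/2$ on $(0,\pi)$ and $\theta'(0)>0>\theta'(\pi)$ are open in $C^1$. So $\Sigma$ is locally an analytic graph over $\nu$.

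Waves with $\nu$ bounded away from zero are precompact in every $C^k$. A limit is either a Stokes wave or zero. If it is zero, then $m\sin\theta/\theta\to1/(3\nu)$ uniformly, and (8) forces the limiting parameter to be $1/3$. Thus $\Sigma\to(0,1/3)$ is a proper local homeomorphism, hence a finite covering.

All waves tend to zero as $\nu\to1/3$, because there is none at $\nu=1/3$. By the Crandall–Rabinowitz theorem on bifurcation from a simple eigenvalue, the nonzero solutions near $(1/3,0)$ form one analytic curve $\theta=a\sin s+O(a^2)$. Equation (8) gives $\nu=\frac13-a+O(a^2)$ on this curve. The covering therefore has exactly one sheet.

The absence of secondary bifurcation for (2) follows from Lemma 5(ii) below and the implicit function theorem. ∎

## 3. The linearized Babenko equation

For real $\psi$ write $\chi=\mathcal H\psi$, $g=\psi+i\chi$, and $\Pi\psi=\operatorname{Re}(Wg)$. The operator $\Pi$ is invertible on every Sobolev space; its inverse is obtained by replacing $W$ with $1/W$. Also $\mathcal M\Pi\psi=|W|^2\psi$, so $\mathcal M$ is invertible too. We record
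$$
\Pi^*1=1,\qquad \mathcal M^*1=1+2K\eta=-\mathcal L1,\qquad \mathcal M\eta'=\eta',\qquad \mathcal L\eta'=0 .
$$

Plotnikov's identity is
$$
\Pi^*\mathcal L\Pi=c^2(K-V).\tag{9}
$$
To verify it, let $v=\operatorname{Re}(Wg)$, so that $Kv=\operatorname{Re}\,i(Wg)'$. Substitute in
$$
\langle\mathcal Lv,v\rangle=\langle(c^2-2\eta)vKv-(\operatorname{Re}W)v^2\rangle,
$$
use $2\operatorname{Re}a\operatorname{Re}b=\operatorname{Re}(\bar ab+ab)$, and integrate the term containing $((Wg)^2)'$ by parts. This gives
$$
\frac2{c^2}\langle\mathcal Lv,v\rangle=2\langle K\psi,\psi\rangle-\langle V|g|^2\rangle-\operatorname{Re}\langle me^{-i\theta}g^2\rangle .
$$
Since $me^{-i\theta}=V-i\omega'$ and $\langle\omega'g^2\rangle=0$, identity (9) follows.

For even $v$ and real $\alpha$, the linearization $\mathcal Lv+2c\alpha K\eta=0$ of (2) is therefore equivalent to
$$
(K-V)\psi=\gamma,\qquad\text{where }\ \Pi\psi=v-c\alpha,\quad\gamma=\alpha/c.\tag{10}
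$$
Given an even solution of (10), define
$$
f=u+i\phi:=-ig'+i\omega'g+\tfrac23\gamma,\qquad F:=-\psi\cos\theta-\chi\sin\theta-\gamma Q .\tag{11}
$$
Equation (10) reads $\chi'=-V\psi-\gamma$. Direct substitution gives the pointwise identities
$$
u=mF,\qquad \phi=-\psi'+m\psi\sin\theta-\theta'\chi,\qquad F'=\phi\cos\theta .\tag{12}
$$

We call the solution of (10) given by $(v,\alpha)=(\dot\eta,\dot c)$ the *tangent field*. For it, $\dot W=i(Wg)'$, so (5) gives $f=\dot\omega$ and $F=\dot Q$. The mean of (2) gives $\langle\eta\rangle=-P/c$, and $\langle\psi\rangle=\langle\dot\eta\rangle-c\dot c$. Hence the tangent field satisfies
$$
\psi(0)+\nu\gamma=-1,\qquad \dot c=c\gamma,\qquad \dot P=(P-c^3)\gamma-c\langle\psi\rangle,\qquad \dot H=c\dot P .\tag{13}
$$
The last identity holds because (2) is the Euler–Lagrange equation of $cP-H$ at fixed $c$, and the partial derivative of this functional in $c$ is $P$.

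**Lemma 5.**

(i) *An even solution of (10) with $\psi(0)+\nu\gamma=0$ has $\psi=0$ and $\gamma=0$.*

(ii) *The map $(v,\alpha)\mapsto\mathcal Lv+2c\alpha K\eta$ from $H^1_{\rm even}\times\mathbb R$ to $L^2_{\rm even}$ is onto. Its kernel is spanned by $(\dot\eta,\dot c)$.*

(iii) *$\dot c$ and $\dot P$ never vanish together.*

(iv) *On odd functions $\mathcal L\ge0$, with kernel spanned by $\eta'$.*

*Proof.* (i) Here $F(0)=0$, so (12) and Proposition 4 give $f=0$. Taking the mean in (11) gives $\gamma=0$. Then $g'=\omega'g$ and $g(0)=0$, so $g=0$.

(ii) The operator $\mathcal L$ is elliptic and self-adjoint, so the map has index one. Its kernel is one-dimensional by (i).

(iii) Otherwise $\dot\eta\neq0$ would be orthogonal to the range in (ii).

(iv) The function $\Pi^{-1}\eta'=\eta'/|W|^2$ is negative on $(0,\pi)$ and lies in $\ker(K-V)$. Apply Lemma 2 with $B=V$, and use (9). ∎

In particular, the hypothesis $\ker\mathcal L=\operatorname{span}\eta'$ of [DP] holds at every critical point of the energy.

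## 4. Counting unstable eigenvalues

Fix $\nu_1>0$. In this section $\nu\in[\nu_1,1/3]$, where $\nu=1/3$ means $\eta=0$ and $c=1$.

**Lemma 6.** *The positive eigenvalues of (3) are bounded uniformly in $\nu\in[\nu_1,1/3]$.*

*Proof.* Let $\lambda\ge1$, and take a real eigenfunction with $\|v\|_{L^2}=1$. It is smooth by ellipticity. The second equation of (3) gives $\|w\|_{H^{-1}}\le C$. The first then gives $\|v\|_{H^{-2}}\le C/\lambda$.

Pair the second equation with $\mathcal Hv$. Since $\lambda\langle w,\mathcal H\mathcal Mv\rangle=\langle w,w'\rangle=0$, we obtain
$$
2c\lambda(1-\langle v\rangle^2)=\lambda\langle w,[\mathcal M,\mathcal H]v\rangle-\tfrac12\langle[\mathcal L,\mathcal H]v,v\rangle .
$$
Commutators of $\mathcal H$ with smooth functions are smoothing, so the right side is bounded. As $|\langle v\rangle|\le C/\lambda$, this bounds $\lambda$. ∎

Fix $\Lambda$ larger than this bound.

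**A symmetric form.** Put
$$
X=\{v\in H^{1/2}:\langle\mathcal Mv\rangle=0\},\qquad \mathcal G=\mathcal M^*K^{-1}\mathcal M,\qquad (Rv)(s)=v(-s).
$$
On $X$ define
$$
S_\lambda(v,\tilde v)=\langle(\mathcal L+2c\lambda\mathcal H-\lambda^2\mathcal G)v,R\tilde v\rangle .
$$
This form is symmetric, because $R$ commutes with $\mathcal L$ and $\mathcal G$ and anticommutes with the skew operator $\mathcal H$.

For $\lambda>0$, the kernel of $S_\lambda$ is isomorphic to the eigenspace of (3). Indeed, the first equation of (3) means that $v\in X$ and $w=\lambda K^{-1}\mathcal Mv+\text{const}$. The constant accounts for the annihilator of $X$, which is spanned by $\mathcal M^*1$.

In terms of the even and odd parts of $v$,
$$
S_\lambda(v,v)=\langle(\mathcal L-\lambda^2\mathcal G)v_e,v_e\rangle-\langle(\mathcal L-\lambda^2\mathcal G)v_o,v_o\rangle+4c\lambda\langle\mathcal Hv_o,v_e\rangle.\tag{14}
$$

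**A finite index.** Identify mean-zero functions with $X$ by $v\mapsto v-\langle\mathcal Mv\rangle$. Let $Y$ be the subspace of Fourier modes $|k|>n$. The operator $\mathcal L-(c^2-2\eta)K$ is bounded on $L^2$. Hence, for large $n$, Gårding's inequality gives
$$
S_\lambda(v,Rv)\ge C^{-1}\|v\|_{H^{1/2}}^2\qquad(v\in Y),
$$
uniformly in $\nu$ and $0\le\lambda\le\Lambda$. So $S_\lambda|_Y$ is invertible.

Its Schur complement is a symmetric $2n\times2n$ matrix, continuous in $(\nu,\lambda)$ and analytic in $\lambda$. It has the same nullity as $S_\lambda$. Let $\iota(\nu,\lambda)$ be its number of negative eigenvalues, minus $n$. Then $\iota$ is locally constant where $S_\lambda$ is nondegenerate. Across an isolated eigenvalue it changes by at most the geometric multiplicity.

For flat water, (14) on the span of $\cos ks$ and $\sin ks$ is a traceless matrix with nonzero off-diagonal entry. So $\iota(1/3,\Lambda)=0$. By Lemma 6 and continuity along the curve of Theorem 1,
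$$
\iota(\nu,\Lambda)=0\quad\text{for all }\nu.\tag{15}
$$
By analyticity in $\lambda$, each wave has only finitely many positive eigenvalues.

**The limit $\lambda\downarrow0$.** Let $\nu<1/3$. Write $v_o=\hat v-\alpha\eta'/\lambda$, where $\langle\hat v,\sin s\rangle=0$. This is an invertible change of coordinates, since $\langle\eta',\sin s\rangle\ne0$. It fixes $Y$, so it preserves $\iota$.

We have $\mathcal H\eta'=-K\eta$ and $\langle\mathcal G\eta',\eta'\rangle=\langle K\eta,\eta\rangle$. In the new coordinates, (14) therefore converges in norm to $\mathcal E[v_e,\alpha]-\langle\mathcal L\hat v,\hat v\rangle$, where
$$
\mathcal E[v,\alpha]=\langle\mathcal Lv,v\rangle+4c\alpha\langle K\eta,v\rangle+\alpha^2\langle K\eta,\eta\rangle\qquad\text{on }X_{\rm even}\times\mathbb R.
$$
By Lemma 5(iv), the odd block contributes $n-1$ negative eigenvalues to the Schur complement. The even block is positive on the even part of $Y$, so it contributes the Morse index $\operatorname{ind}\mathcal E$. Consequently
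$$
\iota(\nu,0+)\ge\operatorname{ind}\mathcal E-1,\quad\text{with equality if $\mathcal E$ is nondegenerate.}\tag{16}
$$

**Lemma 7.** *If $\dot H\ne0$, then $\mathcal E$ is nondegenerate and $\operatorname{ind}\mathcal E-1=j$.*

*Proof.* Differentiating $\langle\eta,1+K\eta\rangle=0$ shows that $\mathbf t=(\dot\eta,\dot c)$ lies in $X_{\rm even}\times\mathbb R$. The bilinear form satisfies
$$
\mathcal E(\mathbf t,(v,\alpha))=\alpha\dot P .
$$
Suppose $(v,\alpha)$ is $\mathcal E$-orthogonal to $X_{\rm even}\times\{0\}$. Then $\mathcal Lv+2c\alpha K\eta$ is a multiple of $1+2K\eta$. Its mean is zero, so it vanishes. By Lemma 5(ii), $(v,\alpha)\in\mathbb R\mathbf t$.

It follows that $\mathcal E$ is nondegenerate when $\dot P\ne0$, and that $\mathcal L|_{X_{\rm even}}$ is nondegenerate when $\dot c\ne0$. Near a zero of $\dot P$ we have $\dot c\ne0$. There the splitting $(X_{\rm even}\times\{0\})\oplus\mathbb R\mathbf t$ is $\mathcal E$-orthogonal, and $\mathcal E[\mathbf t]=\dot c\dot P$. So $\operatorname{ind}\mathcal E$ has exactly the jumps that define $j$.

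For small waves, Stokes' expansion $\eta=a\cos s+O(a^2)$, $c^2=1+a^2+O(a^4)$ gives
$$
\dot c\dot P>0,\qquad \mathcal E[\dot\eta,0]=-2c\dot c\langle K\eta,\dot\eta\rangle<0 .
$$
The form $\mathcal E$ is positive on the hyperplane spanned by $\mathbf t$ and the vectors $(v,0)$ with $\langle v,\cos s\rangle=0$. Thus $\operatorname{ind}\mathcal E=1$ near $\nu=1/3$. The zeros of $\dot P$ are isolated by analyticity, which completes the proof. ∎

**Proof of Theorem 3(a),(b).** Part (a) follows from Lemma 5(iii), (15), (16) and Lemma 7.

For (b), the values of $j$ on the two sides of $\nu_0$ differ. Choose a side on which $j\ne\iota(\nu_0,0+)$. Fix any sufficiently small $\lambda_1>0$. For all $\nu$ on that side and close enough to $\nu_0$,
$$
\iota(\nu,\lambda_1)=\iota(\nu_0,\lambda_1)=\iota(\nu_0,0+)\ne\iota(\nu,0+).
$$
So there is an eigenvalue in $(0,\lambda_1)$. ∎

## 5. The almost-highest wave

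From now on $\nu$ is small, $\ell=\log\nu$, and constants are independent of $\nu$. Put $d=\nu+\operatorname{dist}(\zeta,2\pi\mathbb Z)$. We write $f=\mathcal O(h)$ if $|\partial^kf|\le C_kh\,d^{-k}$ for every $k\ge0$.

### 5.1 Uniform bounds

Apply Lemma 2 with $B=m\sin\theta/\theta$ to the function equal to $\sin(\pi s'/s)$ for $|s'|\le s$ and zero elsewhere in $[-\pi,\pi]$. Since $m$ decreases and $\langle Kf,f\rangle\le\|f\|\|f'\|$, we get $\frac2\pi m(s)\le\pi/s$. Together with $\nu\le Q\le\nu+s$, this gives
$$
Q\asymp d,\qquad m\asymp1/d,\qquad c\asymp1 .
$$
The harmonic extension of $\theta$ is bounded. Its Neumann data are $m\sin\theta$, with $m'=-3m^2\sin\theta$. Local elliptic estimates on half-discs of radius comparable to $d$ give $\theta=\mathcal O(1)$ and $\omega'=\mathcal O(1/d)$ in the closed half-plane. Hence $m,V=\mathcal O(1/d)$ on the axis.

For $0<s<\pi$ put $t=\log\tan(s/2)$. Then $\partial_t=\sin s\,\partial_s$, $\sin s=\operatorname{sech}t$ and $\cos s=-\tanh t$. The kernel (4) becomes $\Gamma(t-t')$, where
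$$
\Gamma(t)=\frac1\pi\log\coth\frac{|t|}2,\qquad \Gamma'(t)=-\frac1{\pi\sinh t},\qquad\widehat\Gamma(\xi)=\frac{\tanh(\pi\xi/2)}\xi .
$$
Thus $\mathcal Hu=\Gamma*u_t$ for even $u$. Put $M=m\sin s$ and $U=V\sin s=M\cos\theta-\theta_t$. Then
$$
\theta=\Gamma*(M\sin\theta),\qquad M_t=M(\cos s-3M\sin\theta).\tag{17}
$$
The functions $\theta$ and $M$, and all their $t$-derivatives, are uniformly bounded.

We also have $\cos\theta\ge1/C$. Otherwise a limit of $t$-translates would have $\theta=\pi/2$ at $t=0$. The inequality $\theta_t\le M\cos\theta$ makes $e^{Ct}\cos\theta$ nondecreasing, so $\theta=\pi/2$ for all $t\le0$. On that half-line $M$ is bounded and $M_t\le M(1-3M)$, which forces $M\le1/3$. Since $\int\Gamma=\pi/2$, equation (17) then gives $\limsup_{t\to-\infty}\theta\le\pi/6$, a contradiction.

### 5.2 Approach to the corner flow

Define
$$
r[u]=\frac{u_t+3Mu\sin\theta}{M\cos\theta}-\mathcal Hu .
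$$

**Lemma 8.** *There is $\epsilon\in(0,\frac12)$ with the following property. If $u=\mathcal O(1)$ is even and vanishes at $s=0$, then for $t_0\le0$,*
$$
|u(t_0)|^3\le Ce^{\epsilon t_0}+C\int_{-\infty}^{-1}e^{-\epsilon|t-t_0|}\,|r[u]|\,dt .
$$

*Proof.* Let $E=u^2/(M\cos\theta)$. Then $E\ge u^2/C$, and $E\to0$ as $t\to-\infty$. By (17),
$$
E_t+(\cos s+3M\sin\theta-\theta_t\tan\theta)E=2u(\mathcal Hu+r[u]).
$$
Since $U>0$, the bracket is at least $\cos s$, which exceeds $3/4$ for $t\le-1$. Multiply by $w=e^{-\epsilon|t-t_0|}$ and integrate:
$$
\frac14\int_{-\infty}^{-1}wE\le\int_{-\infty}^{-1}2wu(\mathcal Hu+r[u]).
$$
The kernel $\Gamma'$ is odd, and
$$
|w(t)-w(t')|\le2\sinh(\epsilon|t-t'|/2)\sqrt{w(t)w(t')}.
$$
Young's inequality therefore gives
$$
\Big|\int_{\mathbb R}2wu\,\mathcal Hu\Big|=\Big|\iint(w(t)-w(t'))\,\Gamma'(t-t')\,u(t)u(t')\Big|\le C\epsilon\int_{\mathbb R}wu^2 .
$$
For small $\epsilon$, the part of this last integral over $t\le-1$ is absorbed on the left. All integrals over $t\ge-1$ are $O(e^{\epsilon t_0})$. Finally, $|u(t_0)|^3\le C\int wu^2$, because $u$ is bounded and Lipschitz in $t$. ∎

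Let
$$
u_1=-\tfrac13(\log M)_t=M\sin\theta-\tfrac13\cos s .
$$
Differentiating (17), and using $\mathcal H\cos s=-\sin s$, gives
$$
r[u_1]=\frac{\sin^2s}{3M\cos\theta}-\frac{\sin s}3=O(e^t).\tag{18}
$$
Apply Lemma 8 to $u_1$ multiplied by a smooth cutoff that is 0 for $t\le\ell$ and 1 for $t\ge\ell+1$. Since $M\asymp1$ on $[\ell,0]$, the residual is $O(e^t+\min(1,e^{\ell-t}))$.

Put
$$
\delta=\epsilon/6,\qquad \varrho(t)=e^{\delta t}+e^{\delta(\ell-t)} .
$$
We obtain $u_1=O(\varrho^2)$ on $\mathbb R$; this bound is trivial outside $[\ell+1,0]$. Hence $M\sin\theta=\frac13+O(\varrho^2)$. Equation (17) now gives $\theta=\frac\pi6+O(\varrho^2)$, and so $M=\frac23+O(\varrho^2)$. Interpolation gives $\theta_t=O(\varrho)$. In particular,
$$
\theta=\frac\pi6+O(\varrho),\qquad U=\frac1{\sqrt3}+O(\varrho).\tag{19}
$$

### 5.3 Linear solutions in the intermediate region

Consider even solutions of
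$$
(K-V)\psi=\gamma+b,\qquad\gamma\in\mathbb R,\quad b=\mathcal O(\nu/d^2).\tag{20}
$$
Call such a family *bounded* if $\|\psi\|_\infty+|\gamma|\le C$. For a bounded family, local elliptic estimates and $\chi=\Gamma*\psi_t$ give $g=\mathcal O(1)$ in the closed half-plane.

**Lemma 9.** *For a bounded family there are bounded numbers $a_\nu\in\mathbb C$ such that*
$$
\psi=\operatorname{Re}(a_\nu e^{i\kappa t})+O(\varrho).\tag{21}
$$

*Proof.* Let $\sigma(\xi)=\xi\tanh(\pi\xi/2)-1/\sqrt3$. Multiplying (20) by $\sin s$ gives
$$
\sigma(-i\partial_t)\psi=\rho,\qquad \rho:=(U-1/\sqrt3)\psi+(\gamma+b)\sin s=O(\min(1,\varrho)).
$$
If $\sigma(\xi)=0$, then $\xi^2$ is real. Indeed, $Z=\cosh\xi y$ then solves the self-adjoint problem
$$
Z''=\xi^2Z,\qquad Z'(0)=0,\qquad \sqrt3\,Z'(\pi/2)=Z(\pi/2).
$$
Inspection of the real and imaginary axes shows that the only zeros in $|\operatorname{Im}\xi|\le3/2$ are the simple zeros $\pm\kappa$. Hence
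$$
\frac1{\sigma(\xi)}=\frac{\sigma_0}{\xi^2-\kappa^2}+\widehat G(\xi),
$$
where $\widehat G$ is analytic and $O(1/(1+|\xi|))$ in that strip. By the Paley–Wiener theorem, $e^{5|t|/4}G\in L^1$. We obtain
$$
\psi=G*\rho+p,\qquad p_{tt}+\kappa^2p=-\sigma_0\rho .\tag{22}
$$
Here $G*\rho=O(\varrho)$. Variation of constants from $t=\ell/2$ gives (21). The numbers $a_\nu$ are bounded because $\psi$ is. ∎

### 5.4 Inner and outer limits

Take a bounded family along a sequence $\nu\to0$, with $\sup d^2|b|/\nu\to0$. Along a subsequence there are two locally smooth limits.

* The *inner limit* is the limit of $\omega(\nu\zeta)-\frac13\log\nu$ and $g(\nu\zeta)$ on the closed half-plane. The $\mathcal O$-bounds hold with $d=1+|\zeta|$. Identities (11)–(12) hold with $\gamma$ replaced by 0.
* The *outer limit* is the limit of $\omega$, $g$ and $\gamma$ away from $2\pi\mathbb Z$. The bounds hold with $\nu=0$ and $\varrho=e^{\delta t}$. Identities (11), (12), (22) and $\chi=\Gamma*\psi_t$ persist.

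In both limits, $m/\cos\theta$ is nonincreasing. The next lemma also applies to real linear combinations of limits that have the same $\omega$.

**Lemma 10.** (i) *An inner limit with $\psi(0)=0$ has $g=0$.*

(ii) *An outer limit with $\psi=O(s^\delta)$ has $g=0$ and $\gamma=0$.*

*Proof.* (i) We have $f(0)=0$ and $f=O(1/(1+|\zeta|))$. Apply Cauchy's theorem to $f^2/\zeta$, then integrate by parts:
$$
0=\int_0^\infty\frac{2u\phi}s\,ds=\int_0^\infty\frac{m\,(F^2)'}{s\cos\theta}\,ds\ge\int_0^\infty\frac{mF^2}{s^2\cos\theta}\,ds .
$$
So $F=0$ and $f=0$. Then $g'=\omega'g$ and $g(0)=0$, so $g=0$.

(ii) We first improve the decay of $\psi$. Since $p\to0$ as $t\to-\infty$, (22) becomes
$$
\psi(t)=G*\rho(t)-\frac{\sigma_0}\kappa\int_{-\infty}^t\sin\kappa(t-t')\,\rho(t')\,dt' .
$$
The operator on the right preserves the bound $O(e^{\beta t})$ for $0<\beta\le5/4$. It annihilates $e^t$, because $1/\sigma$ vanishes at $-i$.

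Suppose $\psi=O(e^{\beta t})$, and let $\beta'=\min(\beta+\delta,5/4)$. If $\beta'\le1$, then $\rho=O(e^{\beta't})$. If $\beta'>1$, then $\rho=2\gamma e^t+O(e^{\beta't})$. In both cases $\psi=O(e^{\beta't})$. After finitely many steps, $\psi=O(s^{5/4})$.

By interpolation $\psi_t\to0$ as $t\to-\infty$, so $\chi=\Gamma*\psi_t$ tends to zero at $s=0$. Moreover,
$$
\chi'=-\gamma-V\psi=-\gamma+O(s^{1/4}),\qquad \chi''=O(s^{-2}).
$$
Thus $\chi'$ is Hölder continuous on the circle. Hence $g$ is $C^1$ in the closed half-plane, with $g(0)=0$. Since $\omega'=O(1/d)$, the function $f$ in (11) is bounded and holomorphic.

By (19),
$$
F=\gamma(s\sin\theta-Q)+O(s^{5/4})=O(s^{1+\delta}).
$$
So $u=mF=O(s^\delta)$. As $u'=O(s^{-2})$, both $u$ and $\phi=\mathcal Hu$ are Hölder continuous.

The proof of Proposition 4 now applies. Identity (7) holds for Hölder functions, and the boundary term at zero is $O(s^{2\delta})$. Inequality (6) passes to the limit, and it gives $I<\pi$ because $\theta(0+)=\pi/6$.

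Thus $f=0$, and its value at $-i\infty$ gives $\gamma=0$. Then $g$ is a constant multiple of $e^\omega$. Since $|e^\omega|\asymp s^{1/3}$ and $g=O(s)$, we conclude that $g=0$. ∎

**Proposition 11.** *A family of solutions of (20) with $\psi(0)+\nu\gamma=O(1)$ is bounded as $\nu\to0$.*

*Proof.* Suppose $\|\psi\|_\infty+|\gamma|\to\infty$ along a sequence. Divide by this quantity and pass to inner and outer limits.

The inner limit has $\psi(0)=0$, so it vanishes by Lemma 10(i). Evaluate (21) on $[\ell+T,\ell+T+2\pi/\kappa]$. Letting $\nu\to0$ and then $T\to\infty$ shows that $a_\nu\to0$.

By (21), the outer limit is then $O(s^\delta)$. By Lemma 10(ii) it vanishes, and $\gamma\to0$.

So, for each $T$, $\psi\to0$ uniformly on $t\le\ell+T$ and on $t\ge-T$. Between these regions, (21) gives $|\psi|\le o(1)+Ce^{-\delta T}$. This contradicts the normalization. ∎

### 5.5 Proof of Theorem 2

Let $(\psi,\gamma)$ be the tangent field. It is bounded, by (13) and Proposition 11.

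**Step 1: the waves converge on both scales.** By (11), $\dot\omega=\mathcal O(1/d)$ on the axis. So $\omega$ has a unique outer limit. By (13), $c$, $P$ and $H$ have bounded derivatives and converge as $\nu\to0$.

Next put
$$
u_2=u_1+\nu\operatorname{Re}\dot\omega=-\tfrac13(\partial_t+\partial_\ell)\log M .
$$
This function is $\mathcal O(1)$, and its value at $s=0$ is $-\frac13+\frac13=0$. By (12), $r[\operatorname{Re}\dot\omega]=0$. So (18) and Lemma 8 give $u_2=O(e^{\delta t})$.

For fixed $t$, the $\ell$-derivative of $\log M_\nu(t+\ell)$ is therefore $O(e^{\delta(t+\ell)})$. This is integrable at $\ell=-\infty$, so $M_\nu(t+\ell)$ converges. Its limit determines the inner $Q$, and hence the inner $\theta$. Thus $\omega$ has a unique inner limit.

**Step 2: matching.** Every inner limit of the tangent field has $\psi(0)=-1$. By Lemma 10(i), all these limits coincide. By (21), it follows that $a_\nu e^{i\kappa\ell}$ converges to some $a_*\in\mathbb C$.

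Consider the real span of all outer limits $(g,\gamma)$ of the tangent field. Each element satisfies $\psi=\operatorname{Re}(ae^{i\kappa t})+O(e^{\delta t})$ for a unique $a\in\mathbb C$. By Lemma 10(ii), $a$ determines the element. Hence there is a real-linear map $\Phi:\mathbb C\to\mathbb R^2$ with $(\gamma,\langle\psi\rangle)=\Phi(a)$ on this span.

Arguing along subsequences, the tangent field therefore satisfies
$$
(\gamma,\langle\psi\rangle)=\Phi(a_*e^{-i\kappa\ell})+o(1).
$$
By (13), there are vectors $\mathbf B_1,\mathbf B_2\in\mathbb R^2$ with
$$
(\dot c,\dot H)=\mathbf B_1\cos\kappa\ell+\mathbf B_2\sin\kappa\ell+o(1).\tag{23}
$$

**Step 3: $\mathbf B_1$ and $\mathbf B_2$ are independent.** We have $\psi(0)\to-1$ and $|\psi'|\le C/\nu$. So $\psi\le-\frac12$ on $|s|\le s_1\nu$, for some fixed $s_1>0$. Choose an even bump function $b_1\ge0$ of integral one, supported in $[-s_1,s_1]$. Put $b=\nu^{-1}b_1(s/\nu)$.

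By Lemma 5(i) and the Fredholm alternative, there is an even solution of
$$
(K-V)\tilde\psi=\tilde\gamma+b,\qquad\tilde\psi(0)+\nu\tilde\gamma=0 .
$$
It is bounded, by Proposition 11. Self-adjointness of $K-V$ gives
$$
\gamma\langle\tilde\psi\rangle-\tilde\gamma\langle\psi\rangle=\langle b,\psi\rangle\le-\frac1{4\pi}.
$$
Thus $|\gamma|+|\langle\psi\rangle|\ge1/C$. By (13), $|\dot c|+|\dot H|\ge1/C$ for all small $\nu$. This is compatible with (23) only if $\mathbf B_1$ and $\mathbf B_2$ are independent.

**Step 4: derivatives.** We claim that $\partial_\ell^kg=\mathcal O(1)$ and $\partial_\ell^k\gamma=O(1)$ for every $k$. Suppose this holds up to order $k$. Differentiating
$$
\partial_\ell\omega=\nu(-ig'+i\omega'g+\tfrac23\gamma)
$$
gives, on the axis,
$$
\partial_\ell^n\omega=\mathcal O(\nu/d),\qquad\partial_\ell^nV=\mathcal O(\nu/d^2)\qquad(1\le n\le k+1).
$$
Now differentiate (10) and $\psi(0)+\nu\gamma=-1$ a total of $k+1$ times in $\ell$. The resulting equations satisfy the hypotheses of Proposition 11. This proves the claim at order $k+1$.

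By (13), the remainder in (23) has bounded $\ell$-derivatives of every order. By interpolation, they all tend to zero.

Integrating (23) from $0$ to $\nu$ gives the expansions of $c$ and $H$. Integration shifts both phases by the same amount, so Step 3 gives $A_1A_2\sin(\alpha_1-\alpha_2)\ne0$.

Finally, by (5), the height is
$$
\eta(0)-\eta(\pi)=\tfrac12(3c)^{2/3}\big(Q(\pi)^{2/3}-\nu^{2/3}\big).
$$
Both $\dot c$ and $\dot Q(\pi)=F(\pi)$ are bounded. This gives the expansion of the height and its monotonicity for small $\nu$. ∎

### 5.6 Proof of Theorem 3(c)

By Theorem 2, the zeros of $\dot H$ are simple for small $\nu$. The number of zeros in $(\nu,1/3)$ is $\frac\kappa\pi\log\frac1\nu+O(1)$.

At these zeros,
$$
\partial_\ell(\dot c\dot H)=\dot c\,\partial_\ell\dot H-\dot H\,\partial_\ell\dot c\longrightarrow\kappa\det(\mathbf B_1,\mathbf B_2)\ne0 .
$$
So for small $\nu$, all jumps of $j$ have the same sign. Since $j=\operatorname{ind}\mathcal E-1\ge-1$, they must be upward as $\nu$ decreases. Hence
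$$
\operatorname{ind}\mathcal E=\frac\kappa\pi\log\frac1\nu+O(1).
$$
This also holds at the zeros of $\dot H$, where $\mathcal E$ has nullity one. By (15) and (16), $N\ge\operatorname{ind}\mathcal E-1$ for every $\nu$. ∎
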